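# Minimax Rates for Heterogeneous Causal Effects over General Function Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The smallest achievable error for estimating a conditional average treatment effect (CATE) has been worked out one model at a time, mostly under Hölder smoothness. We study it for general function classes, with no conditions on the covariates. The propensity score and outcome regressions may lie in any symmetric convex classes of type 2, such as Hölder, Sobolev, additive or kernel balls. Up to logarithms, these classes enter only through their *confounding width* $\rho_k$, the largest hidden bias they can jointly plant at $k$ points. Our first contribution is a geometric theorem: whenever such a bias cannot be planted, it can be removed by a projection. The second is a DR-Learner whose error, for any CATE class, is the oracle rate plus an envelope of $\rho_n$. We give matching lower bounds in fixed designs, which prove a conjecture of Kennedy, and we obtain the minimax rate for the average effect over every such pair of classes. The third concerns a known covariate distribution, where an R-Learner lowers the bias to $\rho_k$ at the price of an effective sample size $n^2/k$. This trade is optimal under an alignment condition. The results fail for $\ell_1$ balls, so the geometric assumption cannot be dropped.

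*Keywords: conditional effects, double robustness, function classes, minimax rate, oracle efficiency.*

## 1 Introduction

How accurately can heterogeneous treatment effects be learned from an observational study, and when is such a study as good as a randomized trial? The usual target is the CATE. Estimating it requires adjusting for a propensity score and outcome regressions, which may be far more complex than the CATE itself.

Kennedy (2023) gave two answers. His DR-Learner accepts any nuisance estimators, and its error exceeds that of an oracle by the product of their errors. His lp-R-Learner replaces this product by the much smaller $n^{-(\alpha+\beta)/d}$, but only for $\alpha$- and $\beta$-smooth nuisances in $d$ dimensions. He asked what happens for other function classes, and conjectured that the second rate is unimprovable when the covariates are fixed.

Later work has sharpened each answer separately. For smooth models, minimax rates were found by Kennedy et al. (2024), Liu and Neykov (2026), and Hou and Li (2026). For black-box learners, sharp bounds for scalar effects were found by Balakrishnan et al. (2023), Jin and Syrgkanis (2025), Gu et al. (2026), Gu (2026), and Hu and Simchi-Levi (2026). The latter bounds describe the worst model compatible with given learning errors. They do not give the rate for the model at hand.

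We show that, for a broad family of nuisance classes, one sequence gives that rate. Let $\rho_k$ be the confounding width, let $\bar\rho_k=\max_{j\le k}j\rho_j/k$, and let $\varepsilon_m$ be the rate for learning the CATE from a trial with $m$ units.

| Problem | Minimax rate, up to logarithms |
|---|---|
| CATE, fixed design | $\varepsilon_n+\rho_n$ |
| Average effect, unknown covariate distribution | $n^{-1/2}+\bar\rho_n$ |
| CATE, known covariate distribution | $\min_{k\ge n}(\varepsilon_{n^2/k}+\rho_k)$ |

With $\bar\rho$ in place of $\rho$, the CATE upper bounds hold for every CATE class. The lower bounds use convexity of that class and, in the last row, an alignment condition. The two sequences $\rho$ and $\bar\rho$ agree whenever $k\rho_k$ is nondecreasing.

Section 2 gives the setup and an illustration. Our contributions follow: (i) the geometry of the confounding width (Section 3); (ii) a DR-Learner and the first two rows of the table (Section 4); and (iii) an R-Learner and the third row (Section 5). Each section begins with related work. Proofs are in Section 7.

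## 2 Setup & Illustration

We observe $n\ge2$ independent units $(X,A,Y)$. The covariate $X$ lies in an arbitrary space, $A\in\{0,1\}$, and $Y\in[-1,1]$. Write
$$D=2A-1,\qquad f(x)=\mathbb E(D\mid X=x),\qquad \mu_z(x)=\mathbb E(Y\mid X=x,A=z).$$
The propensity score is $\pi=(1+f)/2$. The target $\tau=\mu_1-\mu_0$ is the CATE under the usual causal assumptions. We assume overlap: $|f|\le1-\kappa$ for a fixed $\kappa\in(0,1/2]$. The model is
$$f\in\mathcal F,\qquad \mu_0,\mu_1\in\mathcal G,\qquad \tau\in\mathcal T .$$
These requirements need only hold at the design points, or almost surely if $X$ is random. The classes $\mathcal F$ and $\mathcal G$ are convex and symmetric about zero. The class $\mathcal T$ is any class of functions bounded by one.

We study four minimax risks.

- $R_n^{\rm fix}$ is the minimax value of $\mathbb E\,n^{-1}\sum_i|\hat\tau(x_i)-\tau(x_i)|$, at the worst fixed design.
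- $R_n^{\rm unk}$ is the minimax $L_1(\mathbb P)$ risk for iid covariates with an arbitrary unknown distribution.
- $R_n^{\rm kn}$ is the same risk when that distribution is known, at the worst distribution.
- $R_n^{\rm ate}$ is the minimax absolute error for the average effect (ATE) $\mathbb E\,\tau(X)$. Here the covariate distribution is unknown and $\mathcal T$ plays no role.

### 2.1 Notation

Constants $c,C$ may change from line to line. They depend only on $\kappa$ and on constants named in the hypotheses, other than $T$ below. We write $\mathbb P_n$ for sample averages, and $\|\cdot\|$ for Euclidean and operator norms. Suprema and selections are assumed measurable.

A class $\mathcal H$ *has a cube of radius $a$* on a finite set $S$ if $[-a,a]^S\subset\mathcal H|_S$. The class $\mathcal T$ *$u$-shatters* $S$ if there is a function $r$ with the following property: for every sign vector $\sigma$, some $t\in\mathcal T$ satisfies $\sigma_x\{t(x)-r(x)\}\ge u$ on $S$. Let $v_j$ be the supremum of the $u$ for which some $j$ points are $u$-shattered, or zero if there is none. The *oracle rate* is
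$$\varepsilon_m=m^{-1/2}\vee\max_{j\ge1}\min\big(v_j,\sqrt{j/m}\big),\qquad m\ge1 .$$
For a $\gamma$-smooth CATE it is of order $m^{-\gamma/(2\gamma+d)}$.

### 2.2 Simple Motivating Illustration

Suppose $\mathcal F$ and $\mathcal G$ have cubes of radii $a,b\le1$ on the same set $S$. Let $t\in\mathcal T$ satisfy $|t|\le ab/4$ on $S$. Independently at each point of $S$, draw mean-zero signs $(s,s')$ and put
$$f=as/2,\qquad g=bs'/4,\qquad \mu_1=g+t/2,\qquad \mu_0=g-t/2,\qquad \mathbb E(ss')=-4t/(ab).\tag{1}$$
Take $Y\in\{-1,1\}$. Given the signs, the probability of $(D,Y)$ is
$$\tfrac14\{1+Df+Y(g+tf/2)+DY(fg+t/2)\}.\tag{2}$$
Its average over the signs is $1/4$, whatever $t$ is. The signs therefore act as an unmeasured confounder. With one observation at each point of $S$, the data carry no information about effects of size $ab/4$.

This is the mechanism of Robins and Ritov (1997) and Robins et al. (2009). Our main finding is that, for type 2 classes, it is essentially the only obstruction.

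## 3 The Confounding Width

Hu and Peale (2023) introduced the mutual fat-shattering dimension of two classes in order to study multiaccuracy. The width below is an inverse of that dimension, indexed by the product of two scales. For a single class, relations among cubes, entropy and linear approximation are classical (Elton, 1983; Gordon et al., 1987; Mendelson and Vershynin, 2003). Our Lemma 1 is a result of that kind. What we need here is a joint statement for two classes.

**Definition 1.** The *confounding width* $\rho_k$ is the supremum of $ab$ over $a,b\le1$ such that $\mathcal F$ and $\mathcal G$ have cubes of radii $a$ and $b$ on a common set of $k$ points. It is zero if there is no such set. We put $\bar\rho_k=\max_{j\le k}j\rho_j/k$.

For a finite set $S$, let $\|h\|_{\mathcal H,S}=\inf\{u>0:h|_S\in u\,\mathcal H|_S\}$.

**Condition 1 (type 2).** There is $T\ge1$ such that, for $\mathcal H\in\{\mathcal F,\mathcal G\}$ and every set $S$ of at most $k$ points,
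$$\mathbb E\Big\|\sum_i c_i\xi_ih_i\Big\|_{\mathcal H,S}\le T$$
for all finite families $h_i\in\mathcal H$ and all coefficients with $\sum_ic_i^2\le1$. Here the $\xi_i$ are independent standard normal variables.

Throughout, $\ell=\lceil\log_2(kT)\rceil+2$, and $x\lessapprox y$ means $x\le CT^2\ell^C y$. For a subspace $V\subset\mathbb R^J$, let $\operatorname{dist}(\mathcal H,V)$ be the supremum of the Euclidean distance to $V$ over members of $\mathcal H$ bounded by one on $J$.

**Theorem 1.** *Assume Condition 1. Let $J$ index at most $k$ covariate values, possibly repeated, and let $0<\theta\le1/4$. There are a subset $J'\subset J$ of size $j\ge|J|/\ell$ and a subspace $V\subset\mathbb R^{J'}$ of dimension at most $2\theta j$ such that*
$$\operatorname{dist}(\mathcal F,V)\operatorname{dist}(\mathcal G,V)\le \frac{Cj}{\theta^{3}}\Big(\frac{T^2\ell\,k\bar\rho_k}{|J|}+\frac1k\Big).$$

Thus every collection of units contains a large part on which regressing out $V$ removes the confounding, while leaving many degrees of freedom. Neither class needs to be well approximated on its own.

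**Proposition 1.** *The following pairs satisfy Condition 1 with $T\le C\sqrt{\log(2k)}$, and have the stated widths. In the first three rows, constants may depend on the classes.*

| $\mathcal F$ and $\mathcal G$ | Width |
|---|---|
| Hölder balls of orders $\alpha,\beta$ on $[0,1]^d$ | $\rho_k\asymp k^{-(\alpha+\beta)/d}$ |
| Sobolev balls $W^{\alpha,p},W^{\beta,p}$ on $[0,1]^d$, with $2\le p<\infty$ and $\alpha,\beta>d/p$ | $\rho_k\asymp k^{-(\alpha+\beta)/d}$ |
| Sums of Hölder functions of $r$ coordinates each | $\rho_k\asymp k^{-(\alpha+\beta)/r}$ |
| Hölder classes of orders $\alpha,\beta\le1$ on a metric space of diameter at most one | $\rho_k\asymp r_k^{\alpha+\beta}$, where $r_k$ is the largest separation of $k\ge2$ points |
| Reproducing kernel balls of radii $B_1,B_2$, with kernels bounded by one | $\bar\rho_k\le B_1B_2/k$ |
| Linear spaces of dimensions $d_1,d_2$ | $\bar\rho_k\le\min(d_1,d_2)/k$ |

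## 4 DR-Learner

In this section $k=n$.

### 4.1 Previous Work

Regressing a doubly robust pseudo-outcome on covariates goes back to van der Laan (2006). Kennedy (2023) and Foster and Syrgkanis (2023) bound its excess error in terms of nuisance estimation errors. Newey and Robins (2018) showed that training the nuisances on separate samples can replace those errors by biases, and Fisher and Fisher (2023) applied this to conditional effects. Our algorithm uses the same idea.

It also borrows two other devices. A geometric series estimates the inverse propensity score, much as higher-order estimators handle an inverse Gram matrix (Liu et al., 2017). High-leverage units are set aside, in the spirit of Cohen et al. (2015). Together with Theorem 1, these remove the need for smoothness, density bounds or eigenvalue conditions.

### 4.2 Construction & Analysis

**Algorithm 1 (DR-Learner).** Put $L=\lceil C_1\ell\rceil$, $\lambda=c_1/\ell^2$ and $\theta=\lambda/(8\ell)$. Here $C_1$ is chosen large and then $c_1$ small, depending only on $\kappa$.

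*Step 1. Blocks.* Apply Theorem 1 to the units not yet in a block, obtaining $J'$ and $V$. Let $e_i$, $i\in J'$, be the rows of a matrix whose columns are an orthonormal basis of $V$. For $E\subset J'$ put $G_E=n^{-2}\mathrm{Id}+\sum_{i\in E}e_ie_i^{\top}$. Starting from $B=J'$, remove units with $e_i^\top G_B^{-1}e_i>\lambda$, one at a time, until there are none. Declare $B$ a block. Repeat until every unit is in a block.

*Step 2. Folds.* Assign the units of each block independently and uniformly to $L+2$ folds. Call $E\subset B$ *good* if $G_E\succeq\kappa G_B/\{4(L+2)\}$. If $E$ is good, let $H_E$ be the smoother with entries $e_i^\top G_E^{-1}e_{i'}$, for $i\in B$ and $i'\in E$. Otherwise let $H_E=0$.

*Step 3. Nuisance training.* For the units of a given fold, use the next fold (cyclically) for outcomes and the other $L$ folds for treatments.

(a) Let $\hat\mu_z=H_EY$, where $E$ consists of the units in the outcome fold with $A=z$.

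(b) For the $l$th treatment fold $E$, let $\hat f^{(l)}$ be $H_ED$ clipped to $[-1+\kappa/2,\,1-\kappa/2]$. Put $\hat\pi_1^{(l)}=(1+\hat f^{(l)})/2$, $\hat\pi_0^{(l)}=1-\hat\pi_1^{(l)}$, and
$$\hat\omega_z=\sum_{h=0}^{L}\prod_{l=1}^{h}\big(1-\hat\pi_z^{(l)}\big).$$

*Step 4. Pseudo-outcomes.* Return $\hat\varphi=\hat\varphi_1-\hat\varphi_0$, where $\hat\varphi_z=\hat\mu_z+\hat\omega_z\mathbb 1(A=z)(Y-\hat\mu_z)$.

**Theorem 2.** *Assume Condition 1 and fix any design. Let $\mathcal W\subset[-1,1]^n$ be a finite set of weight vectors, which may depend on the design. With probability at least $1-1/n$,*
$$\max_{w\in\mathcal W}\big|\mathbb P_n\{w(\hat\varphi-\tau)\}\big|\lessapprox\bar\rho_n+\sqrt{\frac{\log(2|\mathcal W|)}{n}} .$$

Up to logarithms, the second term is what one would get by observing $Y^1-Y^0$. The class $\mathcal T$ does not appear, so the same pseudo-outcomes serve many second stages. For pointwise estimation, one can apply the theorem to the units in a kernel window, with $w$ proportional to the weights of a local smoother.

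For the whole CATE we use the minimum distance method of Yatracos (1985). Let $\mathcal N\subset\mathcal T$ be a smallest net of radius $C\varepsilon_n$ in supremum norm on the design. Let $\mathcal W=\{\operatorname{sign}(t-t'):t,t'\in\mathcal N\}$, and choose $\hat\tau\in\mathcal N$ to minimize $\max_{w\in\mathcal W}|\mathbb P_n\{w(\hat\varphi-t)\}|$ over $t$. For the ATE, use $\mathbb P_n\hat\varphi$ clipped to $[-2,2]$.

**Corollary 1.** *Under Condition 1, for every $\mathcal T$,*
$$R_n^{\rm fix}\vee R_n^{\rm unk}\lessapprox\varepsilon_n+\bar\rho_n,\qquad R_n^{\rm ate}\lessapprox n^{-1/2}+\bar\rho_n .$$

### 4.3 Optimality

**Condition 2.** The class $\mathcal T$ is convex, is contained in $\mathcal G$, and contains the constant functions with values in $[-\kappa,\kappa]$.

**Theorem 3.**

*(a) Under Condition 2, $R_n^{\rm fix}\ge c(\varepsilon_n+\rho_n)$ and $R_n^{\rm kn}\ge c\,\varepsilon_n$.*

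*(b) If $\mathcal G$ contains the constants in $[-\kappa,\kappa]$, then $R_n^{\rm ate}\ge c\,(n^{-1/2}+\bar\rho_n/\log^2n)$.*

Part (b) and Corollary 1 give the minimax rate for the ATE over every type 2 pair with $\mathcal G$ containing small constants. Part (a) does the same for the CATE whenever $\bar\rho_n\le C(\rho_n+\varepsilon_n)$. Without that restriction, the results still determine $\max_{j\le n}jR_j^{\rm fix}/n$, the worst total error over designs with at most $n$ units, divided by $n$. Up to logarithms and the factor $T^2$, it equals $\varepsilon_n+\bar\rho_n$.

*Remark 1.* Hölder balls have cubes of radii of order $n^{-\alpha/d}$ and $n^{-\beta/d}$ on the regular grid. The two hypotheses behind the $\rho_n$ term in (a) have constant CATEs, so the lower bound $n^{-(\alpha+\beta)/d}$ also holds at every point. In (1), $\mathbb E(Y\mid X)=g+tf/2$, which is $\beta$-smooth when $\alpha\ge\beta$. This proves Kennedy's fixed-design conjecture in his parametrization. That special case is elementary; the work lies in the general upper bound.

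## 5 R-Learner

Second-order estimators can exploit knowledge of the covariate distribution (Robins et al., 2008). For smooth CATEs this was done by Kennedy et al. (2024) and by Liu and Neykov (2026). We obtain the corresponding improvement for general classes, and we need only extra unlabeled covariates.

The estimator combines the residual products of the R-Learner (Nie and Wager, 2021) with pairwise tests in the manner of Le Cam (1973) and Birgé (1983). The projection used in each test depends on the two CATEs being compared. This is why $\mathcal T$ needs no regularity.

### 5.1 Construction

Suppose we have $k-n$ further independent draws of $X$, where $n\le k\le n^2$. If the distribution is known, we can generate them. Put
$$m=n^2/k,\qquad q=n/(2k),\qquad \eta=\kappa/40,\qquad r=C_2\big(T^2\ell^2\bar\rho_k+\ell^{5/2}\varepsilon_m\big),$$
where $C_2$ is a large constant.

**Algorithm 2 (R-Learner).**

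*Step 1. Thinning.* Draw $n'\sim\mathrm{Bin}(k,q)$. Keep $(A,Y)$ for the first $\min(n',n)$ units, and put all $k$ units in random order. Let $\zeta_i$ indicate that $(A_i,Y_i)$ was kept.

*Step 2. Projections.* Let $\mathcal N\subset\mathcal T$ be a smallest net of radius $C\varepsilon_m$ in supremum norm on the $k$ covariates. Call a pair $\{t,t'\}\subset\mathcal N$ *far* if $\mathbb P_k|t-t'|\ge r$. For each far pair, consider the sets of units
$$J=\{i:\ u<\pm(t-t')(X_i)\le(1+\eta)u\},\qquad u\in\{(1+\eta)^hr/2:\ h=0,1,\dots\},$$
and take one that maximizes $u|J|$. Apply Theorem 1 to $J$ with $\theta=1/4$. Let $j=|J'|$, and let $Q$ be the orthogonal projection of $\mathbb R^{J'}$ onto $V^\perp$.

*Step 3. Tests.* For each far pair and either member $t$, put $R_i=Y_i-t(X_i)D_i/2$ and
$$U(t)=\frac1q\sum_iQ_{ii}\zeta_iD_iR_i+\frac1{q^2}\sum_{i\ne i'}Q_{ii'}\zeta_i\zeta_{i'}D_iR_{i'} .$$
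Reject $t$ if $|U(t)|>4\eta uj$. Return any member of $\mathcal N$ that is never rejected, or an arbitrary member if there is none.

### 5.2 Main Error Bound & Oracle Results

**Theorem 4.** *Under Condition 1, for every $\mathcal T$ and every covariate distribution, Algorithm 2 satisfies*
$$\mathbb E\|\hat\tau-\tau\|_{L_1(\mathbb P)}\le C\big(T^2\ell^2\bar\rho_k+\ell^{5/2}\varepsilon_{n^2/k}\big).$$
*In particular, if Condition 1 holds with $k=n^2$, then $R_n^{\rm kn}\lessapprox\min_{n\le k\le n^2}(\bar\rho_k+\varepsilon_{n^2/k})$.*

So $n$ observational units can be exchanged for $n^2/k$ randomized ones, with a residual bias of $\bar\rho_k$. For this exchange to be optimal, the CATE must be complex where the nuisances are.

**Condition 3 (alignment).** There is $c>0$ with the following property, for all $j\le k$ with $\rho_k>0$. The classes $\mathcal F$ and $\mathcal G$ have cubes with $ab\ge c\rho_k$ on some set $S$ of at least $k$ points. Moreover, there are disjointly supported functions $\psi_1,\dots,\psi_j:S\to[-1,1]$, each with average absolute value at least $c/j$, such that $\sum_iu_i\psi_i\in\mathcal T|_S$ whenever $\max_i|u_i|\le cv_j$.

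Condition 3 holds in each of the following cases.

- The CATE is constant. The nuisance classes can then be arbitrary.
- The classes are Hölder or Sobolev balls as in Proposition 1. Take $S$ to be a grid and the $\psi_i$ to be bumps.
- The class $\mathcal T$ is convex and symmetric and depends on one group of covariates, while the widths are attained, up to a constant, by functions of a separate group. Assign each of $j$ shattered values of the first group to about $k/j$ points of the second.

**Theorem 5.** *Under Conditions 2 and 3, $R_n^{\rm kn}\ge c\min_{n\le k\le n^2}(\rho_k+\varepsilon_{n^2/k})$.*

### 5.3 Examples & Illustrations

**Corollary 2.** *Suppose Condition 1 holds with $T$ polylogarithmic in $k$. Suppose the supremum-norm entropies of $\mathcal F,\mathcal G,\mathcal T$ at radius $\epsilon$ are $O(\epsilon^{-p_\pi})$, $O(\epsilon^{-p_\mu})$ and $O(\epsilon^{-p_\tau})$. Put $\nu=1/p_\pi+1/p_\mu$. Up to logarithms,*
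$$R_n^{\rm fix}\vee R_n^{\rm unk}\le n^{-1/(2+p_\tau)}+n^{-\nu},\qquad R_n^{\rm ate}\le n^{-1/2}+n^{-\nu},$$
$$R_n^{\rm kn}\le n^{-1/(2+p_\tau)}+n^{-1/\{1+p_\tau/2+1/(2\nu)\}} .$$
*Suppose also that $\rho_k\asymp k^{-\nu}$, that $v_j\asymp j^{-1/p_\tau}$, and that Conditions 2 and 3 hold. Then the bounds for $R_n^{\rm fix}$, $R_n^{\rm ate}$ and $R_n^{\rm kn}$ are sharp up to logarithms. In all three CATE settings, the oracle rate is then attainable up to logarithms if and only if $\nu\ge1/(2+p_\tau)$.*

For Hölder classes, $\nu=(\alpha+\beta)/d$ and $p_\tau=d/\gamma$. We recover the exponents of Kennedy (2023), Kennedy et al. (2024), and Robins et al. (2009), the last as the root-$n$ threshold for the ATE. These exponents therefore owe nothing to Taylor expansion. They follow from entropy and type.

The usual product of regression rates has exponent $1/(2+p_\pi)+1/(2+p_\mu)$, which is strictly smaller than $\nu$. Kernel balls show the same gain. The standard regression rate for a ball of radius $B$ is $(B^2/n)^{1/4}$, so the product bound is $\sqrt{B_1B_2/n}$. Corollary 1 gives its square.

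Some assumption beyond convexity is needed for these conclusions.

**Proposition 2.** *For each $n$, there are $\ell_1$ balls $\mathcal F=\mathcal G$ of bounded linear functions with $\bar\rho_n\le Cn^{-1/2}$, for which all four risks are at least $cn^{-1/4}$ when $\mathcal T$ consists of the constants in $[-1,1]$.*

## 6 Discussion

For type 2 classes, the cost of confounding is the bias that can be planted at the design points. It is a product of two noiseless quantities, and it does not depend on how well the nuisances can be estimated from noisy data. This answers Kennedy's question about other function classes for this family. It also shows that a suitably split DR-Learner matches his R-Learner bound.

Several questions remain.

1. What is $R_n^{\rm unk}$ when the oracle rate is unattainable? We bound it only between $R_n^{\rm kn}$ and the fixed-design upper bound. The smooth case shows that finer features matter there (Hou and Li, 2026; see also Aronow and Lopatto, 2026, and Dobriban et al., 2026).
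2. Is there one formula that covers both type 2 and sparse classes? By Proposition 2, it must involve more than the confounding width.
3. Can the logarithms be removed, and can the subspaces and nets be found efficiently? Our estimators assume that the classes are known, and we make no claim about running time.

## 7 Proofs

### 7.1 Proof of Theorem 1

**Lemma 1.** *Let $\mathcal H\in\{\mathcal F,\mathcal G\}$, let $J$ index $j\le k$ points, and let $a>0$ and $0<\theta\le1/4$. At least one of the following holds.*

*(i) Some subspace $V\subset\mathbb R^J$ of dimension at most $\theta j$ has $\operatorname{dist}(\mathcal H,V)\le a\sqrt{2j}$.*

*(ii) We have $a<1$, and $\mathcal H$ has a cube of radius $a\sqrt\theta/(8T)$ on at least $\theta j/32$ of the points.*

*Proof.* Let $\mathcal K$ be the convex hull of the matrices $hh^\top$, over $h\in\mathcal H|_J$ bounded by one. Let $\mathcal P=\{P:0\preceq P\preceq\mathrm{Id},\ \operatorname{tr}P\le\theta j/2\}$.

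Suppose some $P\in\mathcal P$ has $\operatorname{tr}\{(\mathrm{Id}-P)K\}\le a^2j$ for all $K\in\mathcal K$. Let $V$ be spanned by its eigenvectors with eigenvalue above $1/2$. Then $\dim V\le\theta j$, and the projection onto $V^\perp$ is at most $2(\mathrm{Id}-P)$. This gives (i).

Otherwise, by the minimax theorem, some $K\in\mathcal K$ has $\operatorname{tr}\{(\mathrm{Id}-P)K\}>a^2j$ for all $P\in\mathcal P$. Taking $P=0$ gives $a<1$. Taking $P$ to project onto the top $\lfloor\theta j/2\rfloor$ eigenvectors of $K$ gives $K\succeq a^2\Pi$, for an orthogonal projection $\Pi$ of rank $s=\lfloor\theta j/2\rfloor+1$.

The restricted invertibility theorem (Spielman and Srivastava, 2012), applied to a rank-$s$ orthogonal projection on $\mathbb R^j$, gives a set $I$ with $|I|\ge\lfloor s/4\rfloor$ and $\Pi_{II}\succeq\{s/(4j)\}\mathrm{Id}$. If $s<4$, take instead one index with $\Pi_{ii}\ge s/j$. In both cases
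$$|I|\ge\theta j/16,\qquad K_{II}\succeq(a^2\theta/8)\,\mathrm{Id}.$$
In particular, the points indexed by $I$ are distinct.

By Condition 1, a centered Gaussian vector with covariance $K_{II}$ has expected $\|\cdot\|_{\mathcal H,I}$ at most $T$. By Jensen's inequality, so does one with covariance $(a^2\theta/8)\mathrm{Id}$. A second use of Jensen's inequality shows that uniform signs $\sigma$ satisfy
$$\mathbb E\|a\sqrt\theta\,\sigma\|_{\mathcal H,I}\le\sqrt{8}\sqrt{\pi/2}\;T<4T .$$
Hence more than half of the vectors $a\sqrt\theta\,\sigma/(8T)$ lie in $\mathcal H|_I$. By the Sauer–Shelah lemma, they realize every sign pattern on a subset of size at least $|I|/2$. Convexity gives the cube. ∎

We now prove the theorem. Put $a_h=2^{-h}$ and $N=\lceil\theta|J|/(32\ell)\rceil$. For $h=0,1,\dots,\ell-2$ in turn, repeatedly remove from $J$ a *piece* of $N$ points on which $\mathcal F$ has a cube of radius $a_h$, until none is left. Let $J_h$ be the union of the pieces removed at stage $h$, and let $J_{\ell-1}$ be the remainder.

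One of these $\ell$ sets has size $j\ge|J|/\ell$. Call it $J'=J_h$. Any subset of $J'$ with at least $\theta j/32$ points has at least $N$ points.

If $h\ge1$, then $\mathcal F$ has no cube of radius $2a_h$ on $N$ points of $J'$. So Lemma 1, with $a=16Ta_h/\sqrt\theta$, gives a subspace $V_1$ of dimension at most $\theta j$ with
$$\operatorname{dist}(\mathcal F,V_1)\le CTa_h\sqrt{j/\theta}.\tag{3}$$
If $h=0$, then (3) holds with $V_1=\{0\}$.

If $h=\ell-1$, then $a_h\le1/(kT)$. Since $\operatorname{dist}(\mathcal G,V_1)\le\sqrt j$, the theorem holds with $V=V_1$.

Otherwise $J'$ is a union of $j/N$ pieces. Apply Lemma 1 to $\mathcal G$ on $J'$, with
$$b=\frac{256\,Tk\bar\rho_k}{\theta^{3/2}a_hN}+\frac1{kT}$$
in place of $a$. Suppose (ii) holds. Then some piece contains $i\ge\theta N/32$ points of the resulting cube. Both classes have cubes on those points, so
$$\frac{a_hb\sqrt\theta}{8T}\le\rho_i\le\frac{k\bar\rho_k}{i}\le\frac{32k\bar\rho_k}{\theta N}.$$
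This contradicts the choice of $b$. Hence some $V_2$ of dimension at most $\theta j$ has $\operatorname{dist}(\mathcal G,V_2)\le b\sqrt{2j}$. Take $V=V_1+V_2$, multiply this bound by (3), and use $N\ge\theta|J|/(32\ell)$. ∎

### 7.2 Proof of Proposition 1

*Type.* For kernel balls and linear spaces, Condition 1 holds with $T=1$. For Sobolev balls it follows from
$$\mathbb E\Big\|\sum_ic_i\xi_ih_i\Big\|_{L_p}\le\sqrt p\,\Big(\sum_ic_i^2\|h_i\|_{L_p}^2\Big)^{1/2},$$
applied to the Bessel potential norm.

For Hölder balls, Whitney's extension theorem (Stein, 1970, Chapter VI) bounds $\|h\|_{\mathcal H,S}$ by a constant times the maximum of $O(k^2)$ linear functionals of $h$. These are its derivatives and normalized Taylor remainders on $S$, and each is bounded on $\mathcal H$. The Gaussian maximal inequality gives $T\le C\sqrt{\log(2k)}$. On a metric space, use McShane's extension theorem in the same way. For a sum of classes, $T$ is at most the sum of their constants.

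*Widths.* A cube of radius $a$ on $k$ points forces the supremum-norm entropy at radius $a/2$ to be at least $k\log2$. In the first three rows, the entropy of $\mathcal F$ is $O(\epsilon^{-d/\alpha})$ or $O(\epsilon^{-r/\alpha})$ (Birman and Solomjak, 1967), and likewise for $\mathcal G$. This gives the upper bounds. Disjoint bumps on a grid give the lower bounds.

On a metric space, a cube of radius $a$ exists on $S$ exactly when $2a$ is at most the separation of $S$ raised to the power $\alpha$. For a kernel ball, a cube of radius $a$ on $j$ points gives $aj\le\mathbb E\sup_h\sum_i\sigma_ih(x_i)\le B\sqrt j$. A linear space has no nontrivial cube on more points than its dimension. ∎

### 7.3 Proof of Theorem 2

**Blocks.** Removing unit $i$ multiplies $\det G_B$ by $1-e_i^\top G_B^{-1}e_i<1-\lambda$. The determinant always lies between $n^{-2\dim V}$ and $2^{\dim V}$. So the number of removals is at most $2\theta j\log(2n^2)/\lambda\le j/2$.

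Each block thus contains at least a fraction $1/(2\ell)$ of the remaining units, and there are at most $C\ell^2$ blocks. In each block, $d_f=\operatorname{dist}(\mathcal F,V)$ and $d_g=\operatorname{dist}(\mathcal G,V)$ satisfy
$$d_f\vee d_g\le\sqrt n,\qquad d_fd_g\lessapprox n\bar\rho_n+1 .\tag{4}$$

**Good sets.** We use the matrix Chernoff bound (Tropp, 2012). A sum of independent positive semidefinite $s\times s$ matrices, each of norm at most $\lambda$, whose mean is at least $p\,\mathrm{Id}$, is at least $(p/2)\mathrm{Id}$ except with probability $se^{-p/(8\lambda)}$.

Each training set includes each unit of its block independently, with probability at least $p=\kappa/\{2(L+2)\}$. Apply the bound to $G_B^{-1/2}G_EG_B^{-1/2}$, splitting the ridge term into small deterministic summands. If $c_1$ is small, all training sets are good with probability at least $1-1/(2n)$.

Let $M_E$ be the matrix with rows $e_i^\top$, $i\in E$, so that $H_E=M_BG_E^{-1}M_E^\top$. For good $E$ we have $\|M_BG_E^{-1/2}\|\le C\sqrt\ell$, $\|G_E^{-1/2}M_E^\top\|\le1$ and $\|G_E^{-1/2}\|\le n$. Hence
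$$\|H_E\|\le C\sqrt\ell,\qquad \text{each row of $H_E$ has squared norm at most }C\ell\lambda= Cc_1/\ell .\tag{5}$$
Let $h$ be bounded by one on $J'$, and write $h=M_{J'}\vartheta+h^\perp$ with $h^\perp\perp V$. Then $\|\vartheta\|\le\sqrt n$, and on $B$,
$$h-H_Eh=h^\perp-H_Eh^\perp+n^{-2}M_BG_E^{-1}\vartheta .$$
Therefore
$$\|h-H_Eh\|\le C\sqrt\ell\,\big(\|h^\perp\|+n^{-1/2}\big).\tag{6}$$

**Inverse weights.** Condition on a fold assignment in which all whole folds are good. Fix a block, a target fold and the arm $z=1$, and drop the subscript $z$. The other arm is identical.

For a treatment fold $E$, let $\bar f=H_Ef$. Suppose $|\bar f_i-f_i|\le\kappa/4$. Then clipping occurs only if $|(H_ED)_i-\bar f_i|>\kappa/4$. By (5) and Hoeffding's inequality, it changes the mean by at most $Cn^{-2}$ when $c_1$ is small. If instead $|\bar f_i-f_i|>\kappa/4$, use the trivial bound $2$. In both cases,
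$$|\mathbb E\hat f_i^{(l)}-f_i|\le C|\bar f_i-f_i|+Cn^{-2}.$$

The weight $\hat\omega_i$ is affine in each $\hat\pi_i^{(l)}$ separately. Its value and slopes are bounded by $4/\kappa$. If all its arguments equal $\pi_i$, it is within $Cn^{-2}$ of $1/\pi_i$, provided $C_1$ is large. The folds are independent, so $\mathbb E\hat\omega_i$ is its value at the means of the arguments. By (6), the vector $\beta_i=\pi_i\mathbb E\hat\omega_i-1$ satisfies
$$\max_i|\beta_i|\le C,\qquad \|\beta\|\le C\ell^{3/2}(d_f+n^{-1/2}).\tag{7}$$

**Error decomposition.** Let $E$ now be the set of treated units in the outcome fold, and let $\Delta=\mu-\hat\mu$. By (5), $\|\Delta\|\le C\sqrt{\ell n}$, whether or not $E$ is good. Summing over the target fold,
$$
\begin{aligned}
\sum_iw_i(\hat\varphi_{1i}-\mu_i)={}&\sum_iw_i\hat\omega_i\{A_i(Y_i-\mu_i)+(A_i-\pi_i)\Delta_i\}
+\sum_iw_i\pi_i\Delta_i(\hat\omega_i-\mathbb E\hat\omega_i)\\
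&-\sum_iw_i\beta_i\{H_E(Y-\mu)\}_i+\sum_iw_i\beta_i(\mu-H_E\mu)_i .
\end{aligned}
$$

Given the other folds, the first sum has independent centered terms. Its sub-Gaussian norm is at most $C\sqrt{\ell n}$ by Hoeffding's inequality. The same bound holds for the third sum, given the treatments in the outcome fold, by (5) and (7).

For the second sum, condition on the outcome fold and reveal the treatment folds one at a time. The $l$th martingale increment has the form $\sum_ic_i(\hat f_i^{(l)}-\mathbb E\hat f_i^{(l)})$, where $c$ is already determined and $\|c\|\le C\|\Delta\|$. Clipping is a difference of two convex 1-Lipschitz functions. After separating the positive and negative $c_i$, the increment is a difference of two convex functions of that fold's treatments. By (5), each has Lipschitz constant at most $C\ell\sqrt n$.

A convex $K$-Lipschitz function of independent variables in $[-1,1]$ has sub-Gaussian norm at most $CK$ about its mean (Talagrand's inequality; Vershynin, 2018, Section 5.2). So the second sum has sub-Gaussian norm at most $C\ell^2\sqrt n$.

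When $E$ is good, (4), (6) and (7) bound the fourth sum, for all $w$ at once, by
$$C\ell^2(d_f+n^{-1/2})(d_g+n^{-1/2})\lessapprox n\bar\rho_n+1 .$$

There are at most $C\ell^3$ combinations of block, fold and arm. Adding over them, $\sum_iw_i(\hat\varphi_i-\tau_i)$ is the sum of two terms. One has sub-Gaussian norm at most $C\ell^5\sqrt n$. The other is $\lessapprox n\bar\rho_n+1$ whenever all training sets are good. A union bound over $\mathcal W$ completes the proof. ∎

### 7.4 Proof of Corollary 1

**Lemma 2.** *Let $1\le m\le k$. On any $k$ points, $\mathcal T$ has a supremum-norm net $\mathcal N$ of radius $C\varepsilon_m$ with $\log|\mathcal N|\le C\ell^2m\varepsilon_m^2$. For iid covariates,*
$$\mathbb E\sup_{t\in\mathcal T}\,(\mathbb P-\mathbb P_k)|t-\tau|\le C\ell\varepsilon_m .$$

*Proof.* If $j$ points are $2\varepsilon_m$-shattered, then $v_j>\varepsilon_m$, and so $j\le m\varepsilon_m^2$. Alon et al. (1997) show that a class bounded by one, which $u$-shatters at most $j$ points, has on any $k$ points a net of radius $Cu$ with logarithmic size at most $C(1+j)\log^2(2k/u)$, for $u\le1$. This gives the first claim, which is trivial if $2\varepsilon_m>1$. The second follows from symmetrization and the maximal inequality over the net. ∎

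Let $t^*\in\mathcal N$ be nearest to $\tau$, and let $w=\operatorname{sign}(\hat\tau-t^*)$. By the definition of $\hat\tau$,
$$\mathbb P_n|\hat\tau-t^*|=\mathbb P_n\{w(\hat\tau-t^*)\}\le2\max_{w'\in\mathcal W}|\mathbb P_n\{w'(\hat\varphi-\tau)\}|+C\varepsilon_n .$$
Theorem 2 and Lemma 2, with $m=k=n$, give both CATE bounds. The exceptional event contributes at most $C/n$, because the loss is bounded. For the ATE, take $w\equiv1$ and use $\mathbb E|\mathbb P_n\tau-\mathbb E\tau|\le2/\sqrt n$. ∎

### 7.5 Proof of Theorem 3

**Part (a).** Take a design of $n$ points carrying cubes of radii $a,b$. Use (1) with the two constants $t=\pm\min(ab/4,\kappa)$. Both priors are supported in the model, since $|f|\le a/2$ and $|\mu_z|\le3b/8$. By (2) they produce the same distribution of the data. Hence $R_n^{\rm fix}\ge c\rho_n$.

For the oracle term, let $j\le n$ and $u<v_j$. By convexity, $\mathcal T$ contains a translate of $[-u,u]^j$ on some $j$ points. Spread the design evenly over these points, or draw it uniformly from them. Take $f=0$, $\mu_1=-\mu_0=t/2$ and $Y\in\{-1,1\}$.

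Neighboring vertices of a concentric cube of radius $u'\le u$ have Kullback–Leibler divergence at most $Cnu'^2/j$. Assouad's lemma (Tsybakov, 2009) gives risk at least $c\min(v_j,\sqrt{j/n})$. Values $j>n$ do not increase this quantity, and $v_1\ge\kappa$. So both risks are at least $c\varepsilon_n$.

**Part (b).** Two constant outcome regressions give $R_n^{\rm ate}\ge c/\sqrt n$. It therefore suffices to show that cubes of radii $a,b$ on $j$ points, with $2\le j\le n$, imply
$$R_n^{\rm ate}\ge\frac{c\,abj}{n\log^2n}-\frac C{\sqrt n}.\tag{8}$$
We hide repeated covariate values by moment matching, as in Wu and Yang (2016) and Zeng et al. (2024).

*Random masses.* Let $K=\lceil C\log n\rceil\ge2$. Let $y_0,\dots,y_K$ be the extremal points of the degree-$K$ Chebyshev polynomial on $[K^{-2},1]$. Let $\omega_i$ be the Lagrange weights that extrapolate from these points to zero. Then $\sum_i\omega_i=1$, and $\sum_i\omega_iy_i^h=0$ for $1\le h\le K$.

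The weights alternate in sign, so $\sum_i|\omega_i|$ is the absolute value of the Chebyshev polynomial at zero. This is at most $\{(K+1)/(K-1)\}^K\le9$. Let $M=y_i$ with probability proportional to $|\omega_i|/y_i$, and in that case let $\chi=\operatorname{sign}\omega_i$. Then
$$\mathbb E(\chi M)\ge\frac{\mathbb E M}{9}\ge\frac1{9K^2},\qquad \mathbb E(\chi M^h)=0\quad(2\le h\le K+1).\tag{9}$$

*Priors.* Take $\mu_0=0$ and $Y\in\{-1,1\}$. Give one point mass $2n$, and set $f=\mu_1=0$ there. Give each other point an independent mass $M$, and set $f=as/2$ and $\mu_1=bs'/2$ there. Under the two priors, the signs have probabilities
$$\tfrac14\{1\pm\chi\,\vartheta(s,s')\},\qquad \vartheta=\tfrac12(as'/2-ss').$$
The covariate distribution is proportional to the masses.

Under uniform signs, $\vartheta$ is orthogonal to $1$, $f$ and $(1+f)\mu_1$. It is therefore orthogonal to the likelihood of a single observation. On the other hand, $\mathbb E(\vartheta\mu_1)=ab/8$.

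*Indistinguishability.* Observe a Poisson number of units at each point, with mean equal to its mass. Except with probability $e^{-cn}$, this supplies $n$ iid units, to which any estimator can be applied.

At one point, the probabilities of a given sequence of $r$ responses under the two priors differ by
$$\frac2{r!}\,\mathbb E(\chi M^re^{-M})\ \mathbb E_{\rm unif}(\vartheta\times\text{likelihood}).$$
The last factor vanishes for $r\le1$, and its absolute values sum to at most one over sequences. For $r\ge2$, expand $e^{-M}$ and use (9). The total variation distance at one point is at most $\sum_{h>K+1}2^h/h!\le n^{-2}$. The points are independent, so the overall distance is at most $1/n$.

*Separation.* The ATE equals $\sum_xM_x\mu_1(x)/(2n+\sum_xM_x)$, with sums over the other $j-1$ points. The denominator lies in $[2n,3n]$, and both sums have variance at most $n$. So, under the two priors, the ATE is within $C/\sqrt n$ in mean of
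$$\pm\frac{(j-1)\,ab\,\mathbb E(\chi M)}{8\{2n+(j-1)\mathbb EM\}} .$$
By (9), this has magnitude at least $cabj/(nK^2)$. Le Cam's two-point argument gives (8). ∎

### 7.6 Proof of Theorem 4

We have $n'\le n$ except with probability $e^{-n/6}$. We may therefore treat the $\zeta_i$ as iid Bernoulli$(q)$ variables, independent of everything else. Condition on the $k$ covariates.

The next lemma is a Hanson–Wright inequality under sparse sampling, in the style of Zhou (2019).

**Lemma 3.** *For $0<x\le1$, $\ \mathbb P\{|U(t)-\mathbb EU(t)|>xj\}\le C\exp(-cx^2q^2j)$.*

*Proof.* The diagonal part of $U(t)$ has $j$ independent terms, each bounded by $2/q$. Hoeffding's inequality handles it.

Let $Q^\circ$ be the off-diagonal part of $Q$, so that $\|Q^\circ\|\le1$. Let $\xi$ and $\xi'$ be the centered versions of the vectors $(\zeta_iD_i)$ and $(\zeta_iR_i)$. After centering and multiplying by $q^2$, the off-diagonal part of $U(t)$ equals
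$$q\,\xi^\top Q^\circ\,\mathbb ER+q\,f^\top Q^\circ\xi'+\xi^\top Q^\circ\xi' .$$
The first two terms are linear, with coefficient vectors of norm at most $2q\sqrt j$. Hoeffding's inequality again gives the required tail. It remains to show that
$$\mathbb E\exp(s\,\xi^\top Q^\circ\xi')\le\exp(Cs^2q^2j)\qquad\text{for }|s|\le c,\tag{10}$$
since a Chernoff bound with $s$ proportional to $x$ then finishes the proof.

The form $\xi^\top Q^\circ\xi'$ is four times the average, over uniformly random subsets $I$, of its restriction to $i\in I$ and $i'\notin I$. By Jensen's inequality we may fix $I$, and then the two groups of units are independent. Symmetrizing each group with independent signs bounds the left side of (10) by $\mathbb E\exp(\sigma^\top\Gamma\sigma')$, where
$$\Gamma_{ii'}=16s\,Q_{ii'}\,\zeta_iD_i\,\zeta_{i'}R_{i'}\qquad(i\in I,\ i'\notin I).$$
For small $|s|$ we have $\|\Gamma\|\le1/2$. Comparing the signs with Gaussian variables bounds the expectation over the signs by
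$$\det(\mathrm{Id}-\Gamma^\top\Gamma)^{-1/2}\le\exp\Big(Cs^2\sum_{i\in I,\,i'\notin I}\zeta_i\zeta_{i'}Q_{ii'}^2\Big).$$
The row and column sums of $(Q_{ii'}^2)$ are at most one. Also $\mathbb Ee^{y\zeta_i}\le e^{2qy}$ for $0\le y\le1$. Apply this inequality first to the indicators in $I$, and then to those outside $I$. The result is $\exp(Cs^2q^2\sum_{i,i'} Q_{ii'}^2)$, which proves (10). ∎

**Size of the level set.** Consider a far pair. Units with $|t-t'|\le r/2$ contribute at most $r/2$ to $\mathbb P_k|t-t'|$. Since $r\ge2/k$, the other units occupy at most $C\ell$ level sets. Hence
$$u|J|\ge\frac{ckr}{\ell},\qquad u^2j\ge\frac{(u|J|)^2}{\ell k}\ge\frac{ckr^2}{\ell^3}.\tag{11}$$
Let $g=(\mu_0+\mu_1)/2\in\mathcal G$. By Theorem 1, (11) and $u\ge r/2$,
$$|f^\top Qg|\le\|Qf\|\,\|Qg\|\le Cuj\Big(\frac{T^2\ell^2\bar\rho_k}{r}+\frac1{kr}\Big)\le\eta uj,$$
provided $C_2$ is large. Moreover $\operatorname{tr}Q\ge j/2$.

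**Means.** Put $\delta=\tau-t$. Since $\mathbb E(Y\mid X,D)=g+\tau D/2$,
$$\mathbb EU(t)=f^\top Qg+\frac12\sum_iQ_{ii}(1-f_i^2)\delta_i+\frac12f^\top Q(\delta f).$$
Let $t^*\in\mathcal N$ be nearest to $\tau$, and suppose $\{t^*,t\}$ is a far pair. For large $C_2$ we have $|\tau-t^*|\le\eta u$ at every unit. Therefore $|\mathbb EU(t^*)|\le2\eta uj$.

On $J'$, the function $\tau-t$ is within $2\eta u$ of a constant equal to $u$ or $-u$. Since $1-f_i^2\ge\kappa$ and $f^\top Qf\ge0$,
$$|\mathbb EU(t)|\ge\frac{\kappa uj}{4}-3\eta uj=7\eta uj .$$

**Conclusion.** By Lemma 3 and (11), each of these two statistics is within $2\eta uj$ of its mean, except with probability $C\exp(-cmr^2/\ell^3)$. There are at most $2|\mathcal N|$ such statistics. By Lemma 2 and the choice of $r$, all the bounds hold together with probability at least $1-C/k$.

On that event, $t^*$ is never rejected, and every $t$ that is far from $t^*$ is rejected. So $\mathbb P_k|\hat\tau-\tau|\le r+C\varepsilon_m$. Lemma 2 converts this into the $L_1(\mathbb P)$ bound. ∎

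### 7.7 Proof of Theorem 5

Fix $k\ge n$ and $j\le k$. Take $S$ as in Condition 3, and let $X$ be uniform on $S$. Put
$$\epsilon=c'\min\big(\rho_k,\ v_j,\ \sqrt{jk}/n\big)$$
for a small constant $c'$. We may assume $\epsilon>0$.

By the Varshamov–Gilbert bound, there are at least $\max(2,e^{j/8})$ sign vectors $\sigma$ with pairwise Hamming distances at least $j/4$. The functions $t_\sigma=\epsilon\sum_i\sigma_i\psi_i$ lie in $\mathcal T|_S$ and are $c\epsilon$ apart in $L_1(\mathbb P)$. Let $P_\sigma$ be the distribution of the data under the prior (1) with $t=t_\sigma$. Let $P_0$ be the distribution with $t=0$.

Given the covariates, the responses at different points are independent. By (2), a point observed once contributes no divergence. At a point observed $r\ge2$ times, let $\Lambda(f,g,t)$ be the likelihood of a given response sequence. Its probabilities under $P_\sigma$ and $P_0$ differ by
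$$\mathbb E_{\rm unif}\{\Lambda(f,g,t)-\Lambda(f,g,0)\}-\frac{4t}{ab}\,\mathbb E_{\rm unif}\{ss'\Lambda(f,g,t)\}.$$
On the relevant range, $|\partial_t\Lambda|\le r$ and $|\partial_f\partial_g\Lambda|\le r^2$. The last expectation is a mixed second difference, so it is at most $abr^2/8$ in absolute value. Thus the two probabilities differ by at most $2r^2\epsilon$.

Each of the $4^r$ sequences has $P_0$-probability at least $11^{-r}$. The $\chi^2$ divergence at this point is therefore at most $C^r\epsilon^2$. A given point is observed exactly $r$ times with probability at most $(n/|S|)^r/r!$, and $|S|\ge k\ge n$. Hence
$$\mathrm{KL}(P_\sigma\,\|\,P_0)\le|S|\,\epsilon^2\sum_{r\ge2}\frac{(Cn/|S|)^r}{r!}\le\frac{Cn^2\epsilon^2}{k}\le Cc'^2j .$$
Fano's inequality gives $R_n^{\rm kn}\ge c\epsilon$. If there are only two hypotheses, use Pinsker's inequality instead. Maximizing over $j$ yields
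$$R_n^{\rm kn}\ge c\min(\rho_k,\varepsilon_{n^2/k})\qquad(n\le k\le n^2).\tag{12}$$

If $\rho_n\le\varepsilon_n$, the theorem follows from Theorem 3(a). Otherwise, take the largest $k\le n^2$ of the form $2^hn$ with $\rho_k>\varepsilon_{n^2/k}$. Then (12) gives $R_n^{\rm kn}\ge c\,\varepsilon_{n^2/k}$.

If $2k\le n^2$, then $\rho_{2k}+\varepsilon_{n^2/(2k)}\le2\sqrt2\,\varepsilon_{n^2/k}$, which proves the claim. If $2k>n^2$, then $\varepsilon_{n^2/k}\ge2^{-1/2}$ and the claim is immediate. ∎

### 7.8 Proofs of Corollary 2 and Proposition 2

**Corollary 2.** As in Section 7.2, the entropy bounds give $\rho_k\le Ck^{-\nu}$ and $v_j\le Cj^{-1/p_\tau}$. Hence
$$\bar\rho_k\le C(k^{-\nu}+k^{-1}),\qquad \varepsilon_m\le Cm^{-1/(2+p_\tau)}.$$
Apply Corollary 1. If $\nu<1/(2+p_\tau)$, also apply Theorem 4 with $k\asymp n^{2/\{1+\nu(2+p_\tau)\}}$, which lies between $n$ and $n^2$. Sharpness follows from Theorems 3 and 5, together with $R_n^{\rm unk}\ge R_n^{\rm kn}$. ∎

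**Proposition 2.** Let $\delta=n^{-1/4}/4$ and $p=\lceil e^{2n\delta}\rceil$. Let $X$ be uniform on $\{-1,1\}^p$, and let $Y\in\{-1,1\}$. Take
$$\mathcal F=\mathcal G=\{x\mapsto b_0+b^\top x:\ |b_0|+\|b\|_1\le\sqrt\delta\}.$$
By the maximal inequality, a cube of radius $a$ on $j$ points satisfies $aj\le\sqrt{2\delta j\log(2p+2)}$. Hence $\bar\rho_n\le C\delta^2\le Cn^{-1/2}$.

Let $P_i$ have $f=\mu_0=\mu_1=\sqrt\delta\,x_i$, so that $\tau=0$. Let $P_0$ have $f=0$ and $\mu_1=-\mu_0=\delta$, so that $\tau=2\delta$. Relative to the uniform distribution, their densities are
$$1+\delta DY+\sqrt\delta\,(D+Y)X_i\qquad\text{and}\qquad1+\delta DY .$$
The $P_0$-expectation of $(dP_i/dP_0)(dP_{i'}/dP_0)$ is one if $i\ne i'$, and at most $1+2\delta$ if $i=i'$. So the $\chi^2$ divergence of $p^{-1}\sum_iP_i^n$ from $P_0^n$ is at most $e^{2n\delta}/p\le1$.

The two-point argument bounds the three random-design risks below by $c\delta$. Averaging over the design gives the same bound for $R_n^{\rm fix}$. ∎
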